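\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\sys}{{\rm sys}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathcal F}}

\title{Finer measurements of Riemannian two-disks and two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Riemannian two-disk of area $A$ and perimeter $\ell$ maps to a trivalent tree with fibers that are points, circles or $\theta$ graphs of length at most $\sqrt{\ell^2+6A}+\epsilon$. For two-spheres of unit area this lowers Balacheff's bound from $7.6$ to $2.45$. We also show that the optimal constant is strictly larger than that of the Calabi--Croke sphere. Our method gives a closed geodesic of length at most $2\sqrt{2A}$ on every Riemannian two-sphere, which is half of Rotman's bound.
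\end{abstract}

\maketitle

\section{Introduction}

This article is about slicing a Riemannian two-disk or two-sphere into short curves of simple topology. Area is written $A(\cdot)$ and length $|\cdot|$. We call \emph{$\theta$-map} a continuous map from such a surface onto a finite trivalent tree with the following fibers: a circle over each interior point of an edge, a $\theta$ graph over each trivalent vertex, and an interior point or the boundary over each terminal vertex. The boundary, if there is one, must be a terminal fiber. Here is our main result.

\begin{theorem}\label{th:disk}
For every $\epsilon>0$, every Riemannian two-disk $D$ has a $\theta$-map whose fibers have length at most
$$
(1+\epsilon)\sqrt{|\partial D|^2+6A(D)}.
$$
\end{theorem}

F. Balacheff \cite[Theorem 1.1]{Ba15} proved this with
$$
\max\Big\{|\partial D|+\sqrt{A(D)},\ \big(4+\tfrac{11\sqrt3}{4}\big)\sqrt{A(D)}\Big\}
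$$
in place of the square root. Our bound is smaller for every disk. For a short boundary the constant drops from $8.76$ to $2.45$. For a long boundary the excess over the trivial lower bound $|\partial D|$ drops from $\sqrt{A(D)}$ to less than $3A(D)/|\partial D|$.

\begin{theorem}\label{th:sphere}
Every Riemannian two-sphere of area less than $1$ has a $\theta$-map whose fibers have length at most $\sqrt6\simeq2.45$.
\end{theorem}

To our knowledge the best previous constant was $2\sqrt3+33/8\simeq7.6$, obtained in \cite{Ba15} after work of L. Guth \cite{Gu05} and Y. Liokumovich \cite{Li14}.

\medskip

There is a natural candidate for the optimal constant. The Calabi--Croke sphere is the double of a flat equilateral triangle. It is conjectured to maximize the length of the shortest closed geodesic among spheres of given area \cite{Cr88}, and it is locally extremal for sweepouts by one-cycles \cite{Ba10}. The $\theta$ graph joining the centers of its two faces through the midpoints of the sides has length $12^{1/4}\sqrt A\simeq1.8612\sqrt A$. It cuts the sphere into three cones, so it is the longest fiber of a $\theta$-map. We prove that this candidate is not the right one.

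\begin{theorem}\label{th:example}
There is a Riemannian two-sphere $M$ on which every $\theta$-map has a fiber longer than $1.866\sqrt{A(M)}$. In particular $\sqrt6$ cannot be replaced by $12^{1/4}$ in Theorem \ref{th:sphere}.
\end{theorem}

Thus Theorem \ref{th:sphere} is within a factor $1.32$ of the optimal constant, whose exact value we do not determine. The example has no bearing on the conjecture about closed geodesics, toward which our method gives the following.

\begin{theorem}\label{th:sys}
Every Riemannian two-sphere $M$ carries a nonconstant closed geodesic of length at most $2\sqrt2\,\sqrt{A(M)}$.
\end{theorem}

The first such inequality is due to C. Croke \cite{Cr88}. It was improved in \cite{NR02,Sa04}, and the best constant we know of is R. Rotman's $4\sqrt2$ \cite{Ro06}. As for Finsler two-spheres, reversible or not, it is shown in \cite[\S2.3]{Ba15} that a constant $C$ in Theorem \ref{th:sphere} gives a closed geodesic of length at most $\frac43\sqrt{3\pi}\,C$ when the Holmes--Thompson area is $1$. The bound $31.1$ obtained there therefore becomes $4\sqrt{2\pi}<10.1$.

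When only simple closed curves are measured, we get the constant $2$. In both parts of the next statement it replaces the constant $7.6$ of \cite{Ba15}.

\begin{theorem}\label{th:loops}
Let $M$ be a Riemannian two-sphere and $L>2\sqrt{A(M)}$.
\begin{enumerate}
\item Some simple loop of length at most $L$ divides $M$ into two disks of area at least $A(M)/3$.
\item The complement of any $n\geq4$ points of $M$ has a pants decomposition by curves of length at most $L$.
\end{enumerate}
\end{theorem}

In Section \ref{sec:prelim} we state a theorem on cutting a disk along chords and deduce all the upper bounds from it. That theorem is proved in Section \ref{sec:disk}. Instead of an induction on the area as in \cite{Ba15}, we select level sets of a single distance function and cut the slabs between them along shortest paths. This scheme comes from the planar separator theorem of R. Lipton and R. Tarjan \cite{LT79}; distance spheres are also the starting point of \cite{Gu05}. Our estimate for a slab has relatives in graph theory, namely the bound on the tree-width of a planar graph by about three times its radius \cite{RS84} and the branch-width bound of \cite{GT12}. The first part of Theorem \ref{th:loops} is a continuous counterpart of the cycle separator theorem of H. Djidjev and S. Venkatesan \cite{DV97}. Section \ref{sec:example} contains the proof of Theorem \ref{th:example}.

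\section{Preliminaries}\label{sec:prelim}

Riemannian metrics are smooth, and a Riemannian disk has smooth boundary. A \emph{subdisk} is a closed embedded disk whose boundary is piecewise smooth and has no cusps. A \emph{chord} of a subdisk $U$ is a properly embedded arc dividing $U$ into two subdisks.

\subsection{Level sets of the distance function}

Let $D$ be a Riemannian disk, $\rho$ the distance to $\partial D$, and $\ell(t)=|\rho^{-1}(t)|$. The coarea formula gives $\int_0^\infty\ell=A(D)$. We use the following classical fact, see also \cite[Chapter 4]{SST03}.

\begin{lemma}[Hartman \cite{Ha64}]
For almost every $t>0$, the set $\{\rho\geq t\}$ is a compact subsurface, possibly empty, whose boundary $\rho^{-1}(t)$ is a finite union of disjoint piecewise smooth simple closed curves without cusps.
\end{lemma}

These values of $t$, together with $0$, will be called \emph{regular}. Since $\{\rho<t\}$ is connected, the components of $\{\rho\geq t\}$ are subdisks when $t$ is regular.

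\subsection{Cutting along chords}

A subdisk is \emph{$\delta$-small} if it has area at most $\delta$ and is the image of the unit disk by a bi-Lipschitz homeomorphism taking each circle centered at the origin to a curve of length at most $\delta$.

\begin{definition}
Fix $\kappa\in\{0,1,2\}$. The \emph{cost} of cutting a subdisk $U$ along a chord $\alpha$ is
$$
|\partial U|+\kappa|\alpha|.
$$
For $0<\delta\leq L$, a subdisk is \emph{$(\kappa,L,\delta)$-divisible} if finitely many successive cuts, each of cost at most $L$, divide it into $\delta$-small subdisks.
\end{definition}

All subdisks occurring in such a division have perimeter at most $L$. The three values of $\kappa$ measure a circle, a $\theta$ graph and a figure eight respectively. The following statement is proved in Section \ref{sec:disk}.

\begin{theorem}\label{th:cut}
Let $D$ be a Riemannian disk, $\kappa\in\{0,1,2\}$ and
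$$
L>\sqrt{|\partial D|^2+(4+2\kappa)A(D)}.
$$
Then $D$ is $(\kappa,L,\delta)$-divisible for every $\delta\in(0,L]$.
\end{theorem}

Applying it to the complement of a tiny geodesic ball, we obtain a version for spheres.

\begin{corollary}\label{cor:cut}
Let $M$ be a Riemannian sphere, $L>\sqrt{(4+2\kappa)A(M)}$ and $\delta\in(0,L]$. Some smooth simple loop divides $M$ into a $\delta$-small disk $B$ and a $(\kappa,L,\delta)$-divisible disk $D$.
\end{corollary}

We pass from cuts to maps by the gluing construction of \cite[\S3.1]{Ba15}.

\begin{lemma}\label{lem:map}
Let $U$ be $(\kappa,L,\delta)$-divisible and $\epsilon>0$. Then $U$ has a $\theta$-map whose circle fibers have length at most $L+\epsilon$. If $\kappa\geq1$, the same bound can be achieved for all fibers.
\end{lemma}

\begin{proof}
We use induction on the number of cuts. On a $\delta$-small disk take the radial coordinate. Otherwise, let the first chord $\alpha$ divide $U$ into $U_1$ and $U_2$, and let $f_i:U_i\to T_i$ be given by induction, with $\epsilon/2$ in place of $\epsilon$.

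Since $\partial U$ has no cusps, some smooth vector field points strictly into $U$ along $\partial U$. Let $\phi_t$ be its flow. The curves $\phi_t(\partial U)$ with $0\leq t<\eta$ are disjoint and fill $U\setminus\phi_\eta(U)$. Form a tree from $[0,\eta]$, $T_1$ and $T_2$ by identifying the three points $\eta$, $f_1(\partial U_1)$ and $f_2(\partial U_2)$. Send $\phi_t(\partial U)$ to $t$, and use $f_i\circ\phi_\eta^{-1}$ on $\phi_\eta(U_i)$. This is a $\theta$-map, and its fiber over the new vertex is $\phi_\eta(\partial U\cup\alpha)$. The maps $\phi_t$ are $(1+O(\eta))$-Lipschitz, so the bounds hold for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:disk} and \ref{th:sphere}]
Take $\kappa=1$. For a disk, combine Theorem \ref{th:cut} and Lemma \ref{lem:map}. For a sphere, use Corollary \ref{cor:cut} and join the trees of $B$ and $D$ at the terminal vertices corresponding to their common boundary.
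\end{proof}

\begin{proof}[Proof of Theorem \ref{th:loops}]
Apply Corollary \ref{cor:cut} with $\kappa=0$ and $\delta<A(M)/3$. Start from $D$ and, as long as the current disk has area greater than $2A(M)/3$, pass to the larger of the two disks into which it is cut. The boundary of the last disk proves (1).

For (2), Lemma \ref{lem:map} gives a $\theta$-map on $M$ whose circle fibers have length at most some $L'<L$. After composing with a diffeomorphism $C^1$-close to the identity, we may assume that the $n$ points go to distinct interior points of edges. Take circle fibers on both sides of each of these images and on the three sides of each trivalent vertex. Each complementary region has at most three boundary curves and punctures in total. Discarding the contractible and peripheral curves, and keeping one curve in each remaining homotopy class, leaves a pants decomposition.
\end{proof}

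\subsection{Existence of short closed geodesics}

The reduction of a figure eight to a closed geodesic used below is well known, see \cite{CC92,NR02}.

\begin{proof}[Proof of Theorem \ref{th:sys}]
Orient $M$ and let $\sys(M)$ be the least length of a nonconstant closed geodesic. Call a Lipschitz homotopy of loops \emph{short} if their lengths are bounded by a constant smaller than $\sys(M)$. By Birkhoff's curve shortening, any Lipschitz loop $\gamma$ with $|\gamma|<\sys(M)$ contracts to a point by a short homotopy. Let $\F(\gamma)$ be the integral of the area form over the resulting singular disk bounded by $\gamma$.

This number does not depend on the contraction. Indeed, two short contractions form a map $S^2\to M$, and if its degree were nonzero, Birkhoff's minimax theorem would give a closed geodesic shorter than $\sys(M)$. (See \cite{Cr88} for both results of Birkhoff.) Hence $\F$ changes along a short homotopy by the signed area swept out, and $\F(\gamma^{-1})=-\F(\gamma)$.

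\begin{claim}
If $\gamma_1,\gamma_2$ have the same base point and $|\gamma_1|+|\gamma_2|<\sys(M)$, then $\F(\gamma_1\gamma_2)=\F(\gamma_1)+\F(\gamma_2)$.
\end{claim}

The difference of the two sides vanishes if one loop is constant. It is unchanged when the pair and its base point are deformed with total length staying below $\sys(M)$. Suppose it is nonzero for some pair, and minimize $|\gamma_1|+|\gamma_2|$ among such pairs. The minimum is attained, because a minimizing sequence can be shortened to pairs of geodesic polygons with a fixed number of short sides, and these form a compact set.

A minimizer consists of two nonconstant geodesic loops. By the first variation formula, their four outgoing unit vectors at the base point add up to zero. Four unit vectors of a plane with zero sum form two opposite pairs. So one of $\gamma_1$, $\gamma_1\gamma_2$, $\gamma_1\gamma_2^{-1}$ is a closed geodesic shorter than $\sys(M)$. This contradiction proves the claim.

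\medskip

Now suppose that $\sqrt{8A(M)}<L<\sys(M)$ and apply Corollary \ref{cor:cut} with $\kappa=2$. The equality $\F(\partial U)=A(U)$ holds for $\delta$-small disks. If a cut of the division splits $U$ into $U_1$ and $U_2$, then $|\partial U_1|+|\partial U_2|\leq L$, and the product $\partial U_1\,\partial U_2$ shortens to $\partial U$ by retracting the doubled chord, sweeping no area. By the claim and induction, $\F(\partial D)=A(D)$. But also $\F(\partial D)=-\F(\partial B)=-A(B)$, a contradiction.
\end{proof}

\section{Cutting a Riemannian disk}\label{sec:disk}

This section is devoted to Theorem \ref{th:cut}. Fix $D$, $\kappa$ and $L$ as in its statement, and put
$$
c=2+\kappa,\qquad L_0=\sqrt{|\partial D|^2+2cA(D)}<L.
$$

\subsection{Reduction to a slab}

\begin{lemma}\label{lem:levels}
There are regular values $0=t_0<\dots<t_k$, with $t_k>\max\rho$, such that for all $i<k$
$$
\max\{\ell(t_i),\ell(t_{i+1})\}+c\,(t_{i+1}-t_i)<L.
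$$
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $L_0+2c\eta<L$, and $n$ with $(n-1)\eta>\max\rho$. Put $s_0=0$. For $1\leq j\leq n$, choose a regular value $s_j\in((j-1)\eta,j\eta)$ at which $\ell$ does not exceed its mean over this interval. The numbers $a_j=\ell(s_j)$ satisfy $a_0=|\partial D|$, $a_n=0$ and $\eta\sum_{j\geq1}a_j\leq A(D)$.

For $\lambda\geq a_0$, the indices $j$ with $a_j\leq\lambda$ cut $[0,n]$ into intervals. Call such an interval $[i,j]$ \emph{good} if
$$
\lambda+c\eta\,(j-i-1)\leq L_0.
$$
We claim that the good intervals, for all $\lambda\geq a_0$ together, cover $[0,n]$. If a point is not covered, then for each $\lambda\geq a_0$ the interval containing it has more than $(L_0-\lambda)/(c\eta)$ interior indices, and $a_j>\lambda$ at all of them. Therefore
\begin{align*}
A(D)&\geq\eta\int_0^{L_0}\#\{j\geq1: a_j>\lambda\}\,d\lambda\\
&>\frac1c\int_0^{L_0}\big(L_0-\max\{\lambda,a_0\}\big)\,d\lambda=\frac{L_0^2-a_0^2}{2c}=A(D),
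\end{align*}
which is absurd.

Increasing $\lambda$ refines the subdivision, so two good intervals are nested or have disjoint interiors. The maximal ones thus tile $[0,n]$. Since $s_j-s_i\leq(j-i+1)\eta$, the values $s_j$ at their endpoints have the required property.
\end{proof}

Let $t<t'$ be regular values and $\Delta$ a component of $\{\rho\geq t\}$. The components of $\{\rho\geq t'\}$ lying in $\Delta$ will be called \emph{holes}. Put
$$
h=t'-t,\qquad\lambda=\max\{\ell(t),\ell(t')\}.
$$

\begin{proposition}\label{prop:slab}
For every $\delta>0$, the disk $\Delta$ can be divided into its holes and $\delta$-small subdisks by cuts of cost at most $\lambda+ch+7\delta$.
\end{proposition}

Theorem \ref{th:cut} follows. Indeed, we may take $\delta$ as small as we like, and apply the proposition successively to the pairs $t_i<t_{i+1}$ of Lemma \ref{lem:levels}. At the last step there are no holes.

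\subsection{A triangulation with disjoint spokes}

Let $\Omega$ be $\Delta$ with the interiors of the holes removed, and put $r=h+\delta$.

\begin{lemma}\label{lem:spokes}
There is a triangulation of $\Omega$ by $\delta$-small subdisks, and a family of pairwise disjoint simple edge paths, called spokes, containing all its vertices, with the following property. Each spoke has length at most $r$, meets $\partial\Delta$ exactly at one end, and can meet a hole only at its other end. A spoke may be a single point of $\partial\Delta$.
\end{lemma}

\begin{proof}
Take a smooth triangulation of $\Omega$. Each triangle carries affine coordinates, in which the metric is bi-Lipschitz to a Euclidean one. After a fine subdivision, every affine triangle contained in a triangle of the triangulation is therefore $\delta$-small.

From each vertex outside $\partial\Delta$, follow a shortest path to $\partial D$ until it reaches $\partial\Delta$. As $\rho$ decreases at unit speed, this arc lies in $\Omega$, has length at most $h$, and meets $\partial\Omega$ at most at its ends. Shortest paths to $\partial D$ neither cross nor branch, so two such arcs are disjoint or nested. Push the nested ones slightly apart, put all of them in general position with respect to the edges, and approximate them by piecewise affine arcs with the same initial points. We get disjoint simple arcs of length at most $r$, still meeting $\partial\Omega$ only at their ends.

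Add as vertices the ends and corners of these arcs and their crossings with the edges. In each triangle, complete the resulting straight-line graph to a triangulation without further vertices. Finally, declare each vertex of $\partial\Delta$ lying on no arc to be a spoke.
\end{proof}

The triangles and the holes will be called \emph{faces}. Let $G$ be the union of $\partial\Delta$ and the spokes. A simple path in $G$ consists of at most two pieces of spokes and at most one arc of $\partial\Delta$. We shall only use two kinds of cuts:
\begin{enumerate}
\item[(a)] a cut of $\Delta$ along a chord of length at most $2r+\delta$;
\item[(b)] a cut of a disk of perimeter at most $\lambda+2r+\delta$ along a chord of length at most $r+\delta$.
\end{enumerate}
Since $2\kappa\leq c\leq4$, both cost at most $\lambda+cr+3\delta\leq\lambda+ch+7\delta$. So it suffices to divide $\Delta$ into its faces by such cuts.

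\subsection{Light sectors}

A \emph{sector} is a subdisk $U$ made of faces, given with a face $Q\subset U$ and a splitting of $\partial U$ into two edge paths $P\subset\partial Q$ and $R\subset G$ with the same two distinct ends. It is \emph{simple} if $P$ is a single edge. The \emph{weight} of $U$ is
$$
w(U)=|\partial U\cap\partial\Delta|+\sum_{\text{holes }H\subset U}|\partial H|.
$$
Weight is additive under cuts, and $w(\Delta)\leq2\lambda$. We call $U$ \emph{light} if $w(U)\leq\lambda$.

\begin{lemma}\label{lem:sector}
Suppose that the sector $U$ is light or that its face $Q$ is a triangle. Then cuts of kind {\rm(b)} divide $U$ into $Q$ and simple sectors. Consequently, such cuts divide every light sector into its faces.
\end{lemma}

\begin{proof}
Either hypothesis gives $|\partial U|\leq\lambda+2r+\delta$. We use induction on the number of edges of $\partial Q$ outside $P$. Let $x,y$ be the ends of $P$, and $xz$ the edge of $\partial Q$ that continues $P$ beyond $x$.

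If $z=y$, then either $U=Q$, or this edge is a chord dividing $U$ into $Q$ and a simple sector.

If $z\neq y$, let $\beta$ be the piece of spoke going from $z$ toward $\partial\Delta$ and stopped at its first point $z'$ on $\partial U$; possibly $z'=z$. We may assume that $z'\in R\setminus\{x\}$. When $Q$ is a hole this is automatic, because $z\notin P$ and the spoke of $z$ contains no other point of $Q$. When $Q$ is a triangle, $P$ is the edge $xy$ and we can exchange $x$ and $y$ if necessary.

If the edge $xz$ lies in $\partial U$, we transfer it from $R$ to $P$. Otherwise $xz\cup\beta$ is a chord of length at most $r+\delta$. On one side of it is a simple sector, bounded by $xz$, $\beta$ and the part of $R$ from $z'$ to $x$. On the other side is a sector with face $Q$, bounded by $P\cup xz$, $\beta$ and the rest of $R$. In both cases $P$ has gained an edge and the hypothesis still holds, which completes the induction.

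The last assertion follows by induction on the number of faces, since sectors contained in a light sector are light.
\end{proof}

\subsection{General case}

We now finish the proof of Proposition \ref{prop:slab}. The disk $\Delta$ is a simple sector, with $P$ any edge of $\partial\Delta$. If it is light we are done. Otherwise choose a simple sector $U$ that is not light and has as few faces as possible. All simple sectors properly contained in $U$ are light.

The holes have total perimeter at most $\lambda$, so $\partial U$ contains an edge of $\partial\Delta$. If $P\subset\partial\Delta$, then $R\subset\partial\Delta$ and $U=\Delta$. If not, $P$ and the pieces of spokes issuing from its ends form a chord $\alpha$ of $\Delta$ with $|\alpha|\leq2r+\delta$. This chord divides $\Delta$ into $U$ and a simple sector $U^*$, which is light because $w(U^*)\leq2\lambda-w(U)$.

\medskip

\noindent{\it First case: $Q$ is a triangle.} Cut $\Delta$ along $\alpha$ if $U\neq\Delta$. By Lemma \ref{lem:sector} we can divide $U$ into $Q$ and light sectors, and then divide these sectors and $U^*$ into faces.

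\medskip

\noindent{\it Second case: $Q$ is a hole.} The spokes issuing from the vertices of $Q$ divide the annulus between $\partial Q$ and $\partial\Delta$ into simple sectors $S_1,\dots,S_m$, in cyclic order. One of them is $U^*$ and the others are properly contained in $U$, so all are light. We shall remove them one after the other, and the point is to choose where to start. Put
$$
d_i=|\partial S_i\cap\partial Q|-|\partial S_i\cap\partial\Delta|,\qquad d=\sum_{i=1}^md_i=|\partial Q|-|\partial\Delta|.
$$
As in the classical cycle lemma, renumber the sectors cyclically, starting just after an index where the partial sums of $d_i-d/m$ are largest. Then $d_1+\dots+d_j\leq jd/m$ for all $j$. For $1\leq j<m$, the disk $V_j=Q\cup S_{j+1}\cup\dots\cup S_m$ thus satisfies
$$
|\partial V_j|\leq\Big(1-\frac jm\Big)|\partial\Delta|+\frac jm\,|\partial Q|+2r\leq\lambda+2r.
$$
A cut of kind (a) divides $\Delta$ into $S_1$ and $V_1$. For $1\leq j<m$, a chord made of one edge and at most one spoke separates $S_{j+1}$ from the rest of $V_j$, and this is a cut of kind (b). We are left with $Q$ and the light sectors $S_i$, to which Lemma \ref{lem:sector} applies. This proves Proposition \ref{prop:slab} and Theorem \ref{th:cut}. \qed

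\section{A sphere wider than the Calabi--Croke sphere}\label{sec:example}

We construct a piecewise flat sphere with five cone points of angle $120^\circ$, where the Calabi--Croke sphere has three. Every $\theta$-map will have to separate them into groups of sizes $1$, $2$, $2$, and we show that this takes a long fiber.

\subsection{Construction}

Write $n_\varphi=(\cos\varphi,\sin\varphi)$ and put $b=0.29$,
\begin{align*}
u&=\sqrt{1-4b^2\sin^240^\circ}-2b\cos40^\circ\simeq0.483599,\\
v&=\frac1{\sin40^\circ}\Big(\frac1{2\cos40^\circ}-b\Big)\simeq0.564267.
\end{align*}
The three inequalities
$$
\langle z,n_{40^\circ}\rangle\leq b,\qquad\langle z,n_{60^\circ}\rangle\leq u\cos60^\circ,\qquad\langle z,n_{20^\circ}\rangle\leq v\sin20^\circ
$$
define right triangles $T_0,T_1,T_2$ in the closed first quadrant of $\R^2$. Their union is a pentagon $\Pi$ with vertices $O=(0,0)$, $(u,0)$, $z_1$, $z_2$, $(0,v)$, where
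$$
z_1=(x_1,y_1)\simeq(0.279871,\,0.117622),\quad z_2=(x_2,y_2)\simeq(0.072704,\,0.364515).
$$
Its angles are $90^\circ,30^\circ,200^\circ,200^\circ,20^\circ$, and
$$
A(\Pi)=\frac{b^2}{\sin80^\circ}+\frac{y_1}2\Big(u-\frac b{\cos40^\circ}\Big)+\frac{x_2}2\Big(v-\frac b{\sin40^\circ}\Big)<0.09569,
$$
the three terms being approximately $0.085397$, $0.006177$ and $0.004112$. Let $X$ be the horizontal side of $\Pi$, $Y$ the vertical side, and $Z$ the union of the other three sides.

Let $\Sigma_0$ be the bipyramid with poles $N,S$ and equatorial vertices $E_1,E_2,E_3$, each of whose six faces is the union of two copies of $T_0$ glued along their vertical sides. Its cone angles are $240^\circ$ at the poles and $200^\circ$ at the $E_i$. Replace the twelve copies of $T_0$ by copies of $\Pi$ glued in the same pattern, with $Z$ in the role of the hypotenuse. We obtain a piecewise flat sphere $\Sigma$ with
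\begin{equation}\label{eq:area}
A(\Sigma)<1.1483.
\end{equation}
We keep the names of the five vertices, which we call \emph{tips}, and of the nine edges. In $\Sigma$ each tip has angle $120^\circ$. The only other singular points are the copies of $z_1$ and $z_2$, of angle $400^\circ$. The copies of $Y$ form three arcs from $N$ to $S$, which we call \emph{diagonals}.

\begin{proposition}\label{prop:theta}
Let $\Theta\subset\Sigma$ be a $\theta$ graph whose three complementary disks contain $1$, $2$ and $2$ tips. Then $|\Theta|\geq2$.
\end{proposition}

Homotopies and isotopies below take place in the complement of the tips. Let $\widehat\Sigma$ and $\widehat\Sigma_0$ be the metric completions of the universal covers of $\Sigma$ and $\Sigma_0$ with the tips removed. They are simply connected piecewise Euclidean complexes with finitely many shapes of cells, and each vertex link is a line or a circle of length at least $360^\circ$. Hence they are ${\rm CAT}(0)$ spaces \cite[Chapter II.5]{BH99}. The stabilizer of a lifted tip in the deck group is cyclic, and its generators translate the link by the cone angle.

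\subsection{Short loops around two tips}

\begin{lemma}\label{lem:pair}
Let $\gamma\subset\Sigma$ be a loop of length less than $2$, homotopic to the boundary of a thin neighborhood of a simple arc $a$ joining two distinct tips. Then $a$ is isotopic to one of the nine edges.
\end{lemma}

\begin{proof}
We first transfer $\gamma$ to $\Sigma_0$. Let $\pi:\Pi\to T_0$ be the nearest point projection and $\psi:\Pi\to T_0$ the radial homeomorphism centered at $O$. For $0<t\leq1$, the map $(1-t)\pi+t\psi$ sends $X,Y,Z$ to the corresponding sides of $T_0$, and sends only $(u,0)$ and $(0,v)$ to its acute vertices. So it induces a map between the punctured spheres that is homotopic to the natural homeomorphism. Its Lipschitz constant is at most $1+O(t)$. The class of $\gamma$ therefore contains a loop of length less than $2$ in $\Sigma_0$.

Let $p,q\in\widehat\Sigma_0$ be the ends of a lift of $a$. The class of $\gamma$ is represented by $g=\tau_p\tau_q$, where $\tau_p,\tau_q$ generate the stabilizers of $p,q$. The cone angles of $\Sigma_0$ exceed $180^\circ$, so the translates of $[q,p]\cup[p,\tau_pq]$ by the powers of $g$ form a geodesic line. Thus $g$ has translation length $2d(p,q)$, and $d(p,q)<1$.

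The edges of $\Sigma_0$ are longer than $1/2$. Any other straight segment between tips starts and ends by crossing a face between a vertex and the opposite side. The altitude of a face is $b/\sin40^\circ>0.45$ from a pole, and $2b=0.58$ from an equatorial vertex. It follows that $[p,q]$ is a single straight segment, and that it is an edge unless both its ends are poles. In the latter case it starts in a rhombus of height $2b$ formed by two faces. If it left this rhombus, its length would exceed $0.58+0.45$. So $a$ is isotopic to an edge or to a diagonal.

\medskip

Suppose that $a$ is the diagonal crossing $E_1E_2$, and return to $\Sigma$. The boundary of a neighborhood of $a$ crosses the edges
$$
E_1E_2,\ NE_1,\ NE_3,\ NE_2,\ E_1E_2,\ SE_2,\ SE_3,\ SE_1
$$
in this cyclic order. This sequence has no backtracking, so $\gamma$ also meets these edges in this order. Moreover, the diagonals separate the three edges at each pole from one another. Folding $\Sigma$ onto $\Pi$, we can thus split $\gamma$ into four paths, each of which, suitably oriented, visits $X,Z,Y,Z$ in this order.

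Let $(x,y)$ and $z'$ be the two points of $Z$ in such a visit. Since $\langle z',n_{20^\circ}\rangle\geq v\sin20^\circ$, the length of the path is at least
$$
y+\|z'-(-x,y)\|\geq v\sin20^\circ+x\cos20^\circ+y\,(1-\sin20^\circ).
$$
At the four vertices of $Z$, the affine function on the right exceeds $0.647$, $0.533$, $0.501$ and $0.564$ respectively. Hence $|\gamma|>2$, a contradiction.
\end{proof}

\subsection{Two geodesic loops}

\begin{lemma}\label{lem:loop}
Let $a_1,a_2$ be disjoint edges of $\Sigma$, and $p$ the tip lying on neither. There is a simple geodesic loop $\sigma$ of length $2$ based at $p$ that separates $a_1$ from $a_2$, meets no singular point other than $p$, and divides the angle at $p$ into two angles of $60^\circ$.
\end{lemma}

\begin{proof}
Up to symmetry there are two cases. Let $H$ be the line $\langle z,n_{40^\circ}\rangle=b$, which contains the side $[z_1,z_2]$. The coordinates below are rounded.

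\medskip

\noindent{\it First case: the edges are $NE_2$ and $SE_3$.} The mirror image of $O$ in $H$ is $2b\,n_{40^\circ}$. By the choice of $u$, the segment from $(-u,0)$ to this point has length $1$. It folds to the billiard path
$$
(u,0)\to(0,\,0.194)\to(0.161,\,0.259)\to O
$$
in $\Pi$, which bounces at interior points of $Y$ and of $[z_1,z_2]$. Lift it to a geodesic from $E_1$ across $NE_3$ to the midpoint of $E_2E_3$, and complete it by the half-turn of $\Sigma$ about this midpoint. The resulting loop passes through six distinct copies of $\Pi$ and crosses exactly the edges $NE_3$, $E_2E_3$, $SE_2$. The half-turn exchanges its two angles at $E_1$.

\medskip

\noindent{\it Second case: the edges are $E_1E_2$ and $SE_3$.} The billiard path that leaves $(0,v)$ along the angle bisector is
$$
(0,v)\to(0.099,\,0)\to(0.148,\,0.275)\to(0,\,0.275).
$$
It bounces at interior points of $X$ and of $[z_1,z_2]$, and its successive directions are $n_{-80^\circ}$, $n_{80^\circ}$, $n_{180^\circ}$, so it hits $Y$ orthogonally. Its length is the abscissa of the mirror image of $(0,-v)$ in $H$, namely $2(b+v\sin40^\circ)\cos40^\circ=1$. Followed there and back, it lifts to a loop at $N$ that passes through six distinct copies of $\Pi$ and crosses exactly the edges $E_1E_3$, $SE_1$, $SE_2$, $E_2E_3$. Its angles at $N$ are $10^\circ+40^\circ+10^\circ$.
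\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{prop:theta}]
Suppose that $|\Theta|<2$. In each of the two disks containing two tips, join these tips by an arc. By Lemma \ref{lem:pair}, these two disjoint arcs are isotopic to disjoint edges $a_1,a_2$. Let $p$ and $\sigma$ be given by Lemma \ref{lem:loop}. Let $\Theta_0$ be the union of a small circle around $p$ and the part of $\sigma$ outside it. After an isotopy, $\Theta$ and $\Theta_0$ are both $\theta$-shaped spines of the pair of pants $\Sigma\setminus(\{p\}\cup a_1\cup a_2)$. Such a spine is unique up to isotopy.

Fix a lift $\hat p\in\widehat\Sigma$ of $p$. Identify its link with $\R$ so that a lift $\hat\sigma$ of $\sigma$ leaves $\hat p$ in direction $0$ and a lift of $\sigma^{-1}$ leaves it in direction $60^\circ$. Let $g$ be the deck transformation taking the latter lift to $\hat\sigma$ reversed, and $\tau$ the one fixing $\hat p$ and translating its link by $-120^\circ$. The three edges of $\Theta_0$ lift to paths from one point $x$ to three points $y$, $\tau y$, $gy$. The same is then true of $\Theta$, so for some $x,y\in\widehat\Sigma$
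$$
|\Theta|\geq d(x,y)+d(x,\tau y)+d(x,gy).
$$
Let $\varphi$ and $60^\circ+\varphi'$ be the directions of $[\hat p,x]$ and $[\hat p,y]$, and define the complex numbers
$$
\xi=d(\hat p,x)\,e^{i\varphi},\qquad\zeta=d(\hat p,y)\,e^{i\varphi'},\qquad\omega=e^{i\pi/3}.
$$
The ${\rm CAT}(0)$ law of cosines gives $d(x,y)\geq|\xi-\omega\zeta|$ and $d(x,\tau y)\geq|\xi-\bar\omega\zeta|$. Since $\omega(\xi-\omega\zeta)+\bar\omega(\xi-\bar\omega\zeta)=\xi+\zeta$, we get
\begin{equation}\label{eq:two}
d(x,y)+d(x,\tau y)\geq{\rm Re}(\xi+\zeta).
\end{equation}
Let $x_t,y_t$, $0\leq t\leq1$, run at constant speed from $\hat p$ to $x,y$. The function $t\mapsto d(x_t,gy_t)$ is convex and equals $|\hat\sigma|=2$ at $t=0$. By the first variation formula, its derivative there is at least $-{\rm Re}\,\xi-{\rm Re}\,\zeta$. (Here and in the law of cosines, a distance in the link greater than $180^\circ$ counts as an angle of $180^\circ$, which only improves the inequalities.) Thus
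$$
d(x,gy)\geq2-{\rm Re}(\xi+\zeta).
$$
Adding this to \eqref{eq:two} gives $|\Theta|\geq2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:example}]
We smooth $\Sigma$ by growing a long thin finger at each singular point, as is done with cusps for the Calabi--Croke sphere in \cite{JS20}. Near such a point the metric is $ds^2+\mu^2s^2d\phi^2$, with $\phi\in\R/2\pi\Z$ and $\mu\in\{1/3,10/9\}$. On $\{s\leq\epsilon\}$ replace it by $\chi_1(s)^2ds^2+\chi_2(s)^2s^2d\phi^2$. Here $\chi_1\geq1$ and $\mu\leq\chi_2\leq2$ are smooth, both equal $2$ near $0$, they equal $1$ and $\mu$ near $\epsilon$, and $\int_0^\epsilon\chi_1=2$. Each finger has area at most $8\pi\epsilon$. By \eqref{eq:area}, for small $\epsilon$ we obtain a smooth sphere $M$ with $A(M)<1.1483$, and the identity $M\to\Sigma$ is $1$-Lipschitz.

Let $f:M\to T$ be a $\theta$-map. Choose a point $m\in T$ such that each component of $T\setminus\{m\}$ contains the images of at most two tips; a median of the five images will do. Then each component of $M\setminus f^{-1}(m)$ contains at most two tips.

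Suppose that $|f^{-1}(m)|<2$. If this connected fiber contained a tip, it would lie in the corresponding finger, and the other four tips would lie in one component of its complement. So it contains no tip. Its complement then has at least three components, so it is a $\theta$ graph whose complementary disks contain $1$, $2$ and $2$ tips. This contradicts Proposition \ref{prop:theta}. Therefore
$$
|f^{-1}(m)|\geq2>1.866\sqrt{1.1483}>1.866\sqrt{A(M)}.\qedhere
$$
\end{proof}

\begin{thebibliography}{SST03}

\bibitem[Ba10]{Ba10} F. Balacheff, \emph{A local optimal diastolic inequality on the two-sphere}, J. Topol. Anal. 2 (2010), 109--121.

\bibitem[Ba15]{Ba15} F. Balacheff, \emph{Measurements of Riemannian two-disks and two-spheres}, Pacific J. Math. 275 (2015), 167--181; arXiv:1401.7184.

\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

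\bibitem[CC92]{CC92} E. Calabi and J. Cao, \emph{Simple closed geodesics on convex surfaces}, J. Differential Geom. 36 (1992), 517--549.

\bibitem[Cr88]{Cr88} C. Croke, \emph{Area and the length of the shortest closed geodesic}, J. Differential Geom. 27 (1988), 1--21.

\bibitem[DV97]{DV97} H. Djidjev and S. Venkatesan, \emph{Reduced constants for simple cycle graph separation}, Acta Inform. 34 (1997), 231--243.

\bibitem[GT12]{GT12} Q.-P. Gu and H. Tamaki, \emph{Improved bounds on the planar branchwidth with respect to the largest grid minor size}, Algorithmica 64 (2012), 416--453.

\bibitem[Gu05]{Gu05} L. Guth, \emph{Lipshitz maps from surfaces}, Geom. Funct. Anal. 15 (2005), 1052--1099.

\bibitem[Ha64]{Ha64} P. Hartman, \emph{Geodesic parallel coordinates in the large}, Amer. J. Math. 86 (1964), 705--727.

\bibitem[JS20]{JS20} A. Jabbour and S. Sabourau, \emph{Sharp upper bounds on the length of the shortest closed geodesic on complete punctured spheres of finite area}, arXiv:2009.10144.

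\bibitem[Li14]{Li14} Y. Liokumovich, \emph{Slicing a 2-sphere}, J. Topol. Anal. 6 (2014), 573--590.

\bibitem[LT79]{LT79} R. Lipton and R. Tarjan, \emph{A separator theorem for planar graphs}, SIAM J. Appl. Math. 36 (1979), 177--189.

\bibitem[NR02]{NR02} A. Nabutovsky and R. Rotman, \emph{The length of the shortest closed geodesic on a 2-dimensional sphere}, Int. Math. Res. Not. 2002, no. 23, 1211--1222.

\bibitem[RS84]{RS84} N. Robertson and P. Seymour, \emph{Graph minors. III. Planar tree-width}, J. Combin. Theory Ser. B 36 (1984), 49--64.

\bibitem[Ro06]{Ro06} R. Rotman, \emph{The length of a shortest closed geodesic and the area of a 2-dimensional sphere}, Proc. Amer. Math. Soc. 134 (2006), 3041--3047.

\bibitem[Sa04]{Sa04} S. Sabourau, \emph{Filling radius and short closed geodesics of the 2-sphere}, Bull. Soc. Math. France 132 (2004), 105--136.

\bibitem[SST03]{SST03} K. Shiohama, T. Shioya and M. Tanaka, \emph{The geometry of total curvature on complete open surfaces}, Cambridge University Press, 2003.

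\end{thebibliography}

\end{document}
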